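# Distinguished representations, the Shimura correspondence and the metaplectic fundamental lemma of Jacquet and Mao

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a split, simple, simply connected group of type $A_r$ ($r\ge2$), $D$, $E$ or $G_2$, and let $X$ be the symmetric space of its duality involution. We prove that Kloosterman integrals on $X$ agree, up to an explicit transfer factor, with Kloosterman integrals on the metaplectic double cover of $G$. The identity holds for the whole spherical Hecke algebra of $G$, and extends the Jacquet–Mao fundamental lemma from $\mathrm{GL}_n$ to these groups. Over function fields, we deduce that a generic genuine cusp form with principal series components has a Shimura lift. Unless this lift is Eisenstein, it can be chosen cuspidal, generic and distinguished.

## 1. Introduction

Let $H$ be the fixed group of an involution of a reductive group $G$. A representation of $G$ is distinguished by $H$ if it carries a nonzero $H$-invariant linear form. For a cuspidal automorphic representation, one asks that the period integral over $H$ be nonzero. Following Jacquet, one expects the distinguished representations to be the lifts from some other group.

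Every quasi-split group has a duality involution $\iota$, constructed by Prasad [Pra]. Yang [Yan] studied its twist by a quadratic Galois conjugation over finite fields. By comparing two sums of a Bessel function, he showed that generic Shintani lifts are distinguished. He also proved that $\pi^\iota\cong\pi^\vee$ for generic $\pi$ over finite and $p$-adic fields. So for $\iota$ itself the usual symmetry condition for distinction always holds. Where, then, do the distinguished representations come from?

For $\mathrm{GL}_n$ the fixed group is orthogonal, and Jacquet [Jac] conjectured that they come from the double cover. He proposed to compare Kloosterman integrals on symmetric matrices with those on the cover. The unramified identity behind this comparison is the Jacquet–Mao fundamental lemma. It was proved by Jacquet for $n=2$ and by Mao [Mao] for $n=3$. Do [Do1, Do2] proved it for the unit element and all $n$, adapting Ngô's proof of the Jacquet–Ye lemma [Ngo]. We know of no earlier case outside type $A$. This paper proves the identity for the simply-laced groups and for $G_2$.

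From now on, $G$ is split, simple and simply connected, of type $A_r$ ($r\ge2$), $D_r$, $E_r$ or $G_2$. Its dual Coxeter number is $h^\vee$. Fix a pinning, with torus $T$, maximal unipotent subgroup $U$ and simple root coordinates $\chi_i:U\to\mathbb G_a$. Put $\chi=\sum\chi_i$. Let $\theta$ be the anti-involution that is trivial on $T$ and acts on each simple $\mathrm{SL}_2$ by
$$\begin{pmatrix}a&b\\c&d\end{pmatrix}\mapsto\begin{pmatrix}a&-c\\-b&d\end{pmatrix}.$$
Then $g\mapsto\theta(g)^{-1}$ is $\iota$ up to an inner automorphism. Let $X$ be the component of $\{x\in G:\theta(x)=x\}$ containing $T$. The group $G$ acts on it by $x\cdot g=\theta(g)xg$, and we write $H_x$ for the stabilizers. For $G=E_8$, for example, they have type $D_8$.

Let $F$ be a non-archimedean local field with integers $\mathcal O$, uniformizer $\varpi$ and residue field $\mathbb F_q$ of odd characteristic $p$. Let $K=G(\mathcal O)$, let $\psi$ be an additive character of conductor $\mathcal O$, and let $\widetilde G$ be the double cover of $G(F)$. For a test function $\phi$ on $X(F)$ and a genuine test function $f$ on $\widetilde G$, put
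$$I(t,\phi)=\int_{U(F)}\phi(\theta(u)tu)\,\psi(2\chi(u))\,du,$$
$$J(\tilde t,f)=\int_{U(F)^2}f(\theta(u_1)\tilde t u_2)\,\psi(\chi(u_1)+\chi(u_2))\,du_1du_2 .$$
Let $\phi_0$ be the characteristic function of $X(\mathcal O)$. For $h$ in the spherical Hecke algebra $\mathcal H$ of $G(F)$, put $(\phi*h)(x)=\int\phi(x\cdot g^{-1})h(g)\,dg$. Section 2 defines a section $\mathbf s:T(F)\to\widetilde G$ and the Shimura homomorphism $h\mapsto\tilde h$. For $t=\prod\alpha_i^\vee(t_i)$, the transfer factor is
$$\Delta(t)=\prod_i|t_i|^{-1/2}\gamma_\psi(-t_i),$$
where $\gamma_\psi(a)$ is the Weil index of $x\mapsto\psi(ax^2)$.

Here is the main theorem.

**Theorem 1.1.** *Assume that $F$ has characteristic $p\nmid 2h^\vee$, or that $F$ has characteristic zero and $p$ exceeds a bound depending only on $G$. Then for all $h\in\mathcal H$ and $t\in T(F)$,*
$$J(\mathbf s(t),\tilde h)=\Delta(t)\,I(t,\phi_0*h).$$

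The second theorem is a global statement of the form "lifts are distinguished". Call an automorphic representation $\pi$ of $G$ a *Shimura lift* of a genuine automorphic representation $\tilde\pi$ if, at almost all places, $h$ acts on the spherical vector of $\pi$ as $\tilde h$ acts on that of $\tilde\pi$.

**Theorem 1.2.** *Let $\mathbb F$ be a global function field of characteristic $p\nmid2h^\vee$, with adeles $\mathbb A$. Let $\tilde\pi$ be a genuine cuspidal representation of $\widetilde G(\mathbb A)$ with a nonzero $\psi$-Whittaker coefficient. Assume that every local component of $\tilde\pi$ is a subquotient of a principal series. Then $\tilde\pi$ has a Shimura lift.*

*Suppose this lift is not nearly equivalent to a representation induced from a cuspidal representation of a proper Levi subgroup. Then it can be chosen cuspidal, globally generic, and with a nonzero period over $H_x$ for some $x\in X(\mathbb F)$.*

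We do not prove the converse of Theorem 1.2, a number field version of it, or smooth transfer. Types $B$, $C$ and $F_4$ are excluded because the cover splits over one of the simple $\mathrm{SL}_2$'s, so the rank one identity of Lemma 2.1 fails.

The strategy is Ngô's. We let the zeros of the $t_i$ move on the affine line, and show that both integrals are traces of intersection complexes. It is then enough to compare them when the zeros are distinct. In place of matrix calculations we use Zastava spaces, as in [BFGM] and [SW], and the cleanness argument of Frenkel, Gaitsgory and Vilonen [FGV] (see [Gai] for covers). The main new input is Proposition 3.1, an estimate for the polar parts of the phase on each top-dimensional component of a central fibre. Its proof uses rank one moves modelled on the crystal operators of [BFG].

Section 2 fixes notation and treats rank one. Section 3 proves the dimension estimates, and Section 4 studies the sheaves. Theorems 1.1 and 1.2 are proved in Sections 5 and 6.

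## 2. General notations and preliminaries

Let $\alpha_i$, $\alpha_i^\vee$, $\omega_i$ ($1\le i\le r$) be the simple roots, simple coroots and fundamental weights. Let $x_{\pm i}$ be the upper and lower root subgroups of the $i$-th $\mathrm{SL}_2$. For a cocharacter $\lambda=\sum n_i\alpha_i^\vee$, write $\lambda\ge0$ if all $n_i\ge0$, and put $n=\sum n_i=\langle\rho,\lambda\rangle$. Compact groups of integral points have volume $1$.

### 2.1. The involution and the minors

Let $n_0$ be the canonical representative of the longest Weyl element. Comparing the two sides on $T$ and on simple root subgroups gives
$$\theta(g)^{-1}=n_0^{-1}\iota(g)n_0,\qquad\text{and moreover}\quad\chi(\iota(u))=-\chi(u).\tag{2.1}$$
The variety $X$ is the orbit of $1$. It is smooth, and closed in $G$. Its open cell consists of the elements $\theta(u)tu$.

The weights $\omega_i$ and $\omega_i-\alpha_i$ of the $i$-th fundamental Weyl module span the standard representation of the $i$-th $\mathrm{SL}_2$. Let
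$$M_i(g)=\begin{pmatrix}A_i&B_i\\C_i&D_i\end{pmatrix}$$
be the corresponding matrix coefficients. For $g=\theta(u_1)tu_2$ we have
$$A_i=t_i,\quad B_i=A_i\chi_i(u_2),\quad C_i=-A_i\chi_i(u_1),\quad \det M_i=A_i^2/\alpha_i(t).\tag{2.2}$$
In particular $\det M_i$ is a monomial in the $A_j$ with $j\ne i$. Left (right) multiplication of $g$ by the $i$-th $\mathrm{SL}_2$ multiplies $M_i$ on the left (right). It does not change the first row (column) of $M_j$ for $j\neq i$.

The highest weight row of $g$ in the $i$-th module is $t_i$ times that of $u_2$, and these rows determine $u_2$. The same holds for columns and $u_1$. Suppose $g\in K\varpi^\xi K$ with $\xi$ antidominant. It follows that $\operatorname{val}t=\xi+\lambda$ with $\lambda\ge0$, and that:

- the poles of $u_1,u_2$ are bounded in terms of $\lambda$, and $\chi_i(u_j)$ has a pole of order at most $n_i$;
- if $\lambda=0$, then $u_1,u_2$ are integral;
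- if $\lambda=\alpha_i^\vee$, then $u_1,u_2\in x_i(F)U(\mathcal O)$.

### 2.2. The double cover

The cover $\widetilde G$ is defined by the quadratic Hilbert symbol $(\cdot,\cdot)$, as in [Ste]. It splits canonically over $U(F)$, $\theta(U)(F)$ and $K$. Let $\tilde\alpha_i^\vee(a)$ be Steinberg's lift of $\alpha_i^\vee(a)$. For our types,
$$\tilde\alpha_i^\vee(a)\tilde\alpha_i^\vee(b)=(a,b)\,\tilde\alpha_i^\vee(ab)\quad\text{for every }i.$$

Colour the Dynkin diagram black and white, so that adjacent nodes have different colours. Put
$$\mathbf s(t)=\prod_{i\text{ black}}\tilde\alpha_i^\vee(t_i)\prod_{i\text{ white}}\tilde\alpha_i^\vee(t_i).$$
Then $\mathbf s(T(\mathcal O))\subset K$. The element $\mathbf s(\tau^2)$ commutes with the preimage of $T(F)$, and $\mathbf s(\tau^2t)=\mathbf s(\tau^2)\mathbf s(t)$.

The normalized Satake transform $S$ identifies the genuine spherical Hecke algebra with Weyl group invariants [McN, GG]. So for $h\in\mathcal H$ there is a unique $\tilde h$ such that $S\tilde h$ is supported on the cosets $\pm\mathbf s(\varpi^{2\mu})T(\mathcal O)$ and
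$$S\tilde h(\mathbf s(\varpi^{2\mu}))=Sh(\varpi^\mu).$$
The map $h\mapsto\tilde h$ is an injective $*$-homomorphism. Let $f_0$ be the image of the unit.

For antidominant $\kappa$, let $h_\kappa\in\mathcal H$ have as Satake transform the irreducible character of the dual group with extreme weight $\kappa$. The $h_\kappa$ form a basis of $\mathcal H$. On $K\varpi^\kappa K$, the function $h_\kappa$ equals $q^{\langle\rho,\kappa\rangle}$. At $\mathbf s(\varpi^{2\kappa})$, the function $\tilde h_\kappa$ equals $q^{2\langle\rho,\kappa\rangle}$.

### 2.3. Rank one

For units $c=(c_i)$, let $I_c$ and $J_c$ be the integrals formed with $\chi_c=\sum c_i\chi_i$ in place of $\chi$. Let $\eta$ be the quadratic character of $\mathbb F_q^\times$.

**Lemma 2.1.**

1. *If $\operatorname{val}t=2\kappa$, then $J_c(\mathbf s(t),\tilde h_\kappa)=\Delta(t)I_c(t,\phi_0*h_\kappa)$.*
2. *If $\operatorname{val}t=\alpha_i^\vee$, then $J_c(\mathbf s(t),f_0)=\eta(c_i)\Delta(t)I_c(t,\phi_0)$.*

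*Proof.* (1) Only integral $u,u_1,u_2$ contribute, and a single coset contributes to the convolution. So $J_c=q^{2\langle\rho,\kappa\rangle}$ and $I_c=\Delta(t)=q^{\langle\rho,\kappa\rangle}$.

(2) Put $a=t_i$. The element $x_{-i}(-b_1)\alpha_i^\vee(a)x_i(b_2)$ is integral exactly when the $y_j=ab_j$ are integral and $y_1y_2\equiv1 \bmod \varpi$. It is then a product of integral elements
$$x_{-i}(*)\,w_i(y_2)\,x_{-i}(a/y_2),\qquad w_i(y)=x_i(y)x_{-i}(-1/y)x_i(y).$$
Steinberg's relation $x_{-i}(e)=x_i(1/e)w_i(-1/e)x_i(1/e)$ now gives
$$f_0\big(x_{-i}(-b_1)\tilde\alpha_i^\vee(a)x_i(b_2)\big)=(a,-y_2)=\eta(-y_2)=\eta(-y_1).$$

If $i$ is black, then $\mathbf s(t)=\tilde\alpha_i^\vee(a)t'$ with $t'\in K$. If $i$ is white, then $\mathbf s(t)=t'\tilde\alpha_i^\vee(a)$. With $b=\alpha_i(t')^{-1}$, both cases give
$$J_c=\sum_{y\in\mathbb F_q^\times}\eta(-y)\,\psi\big(c_i(y+b/y)/a\big),\qquad I_c=\sum_{y^2=b}\psi(2c_iy/a).$$
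By Salié's classical evaluation, $J_c=\eta(c_i)\sum_{x\in\mathbb F_q}\psi(-x^2/a)\cdot I_c$. The Gauss sum here is $\Delta(t)$. ∎

## 3. Dimension estimates

In this section $k=\overline{\mathbb F}_q$, $F=k((z))$ and $\mathcal O=k[[z]]$. For $\xi$ antidominant and $\lambda\ge0$, consider the varieties
$$Y^\xi_\lambda=\{(u_1,u_2)\in(U(F)/U(\mathcal O))^2:\theta(u_1)z^{\xi+\lambda}u_2\in Kz^\xi K\},$$
$$Y^X_\lambda=\{u\in U(F)/U(\mathcal O):\theta(u)z^\lambda u\in X(\mathcal O)\}.$$
Let $V=\bigoplus_i z^{-n_i}\mathcal O/\mathcal O$. Taking polar parts of the $\chi_i$ defines maps
$$m=(m_1,m_2):Y^\xi_\lambda\to V\times V,\qquad m:Y^X_\lambda\to V.$$

**Proposition 3.1.** *Assume $n\ge1$.*

1. *$\dim Y_\lambda^\xi\le n$, and $m$ does not vanish identically on any component of dimension $n$.*
2. *If $n\ge2$, every $n$-dimensional component $\Sigma$ of $Y^0_\lambda$ satisfies $\dim m(\Sigma)\ge2$.*
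3. *$\dim Y^X_\lambda\le(n-1)/2$. If $n\ge2$, then $m$ is nonconstant on every component of dimension $(n-1)/2$.*

*Proof.* Let $\mathbf O$ be $Kz^\xi K$ or $X(\mathcal O)$. It is homogeneous under $K\times K$ or $K$. We work modulo a deep congruence subgroup, so that $\mathbf O$ is a smooth irreducible variety. For a closed irreducible $\Omega\subset\mathbf O$, let $\operatorname{val}\Omega$ be the cocharacter given by the generic valuations of the $A_i$.

To a component $\Sigma$ attach the closure $\Omega_\Sigma$ of the set of elements
$$\tau\,\theta(u_1)z^{\xi+\lambda}u_2,\qquad\text{respectively}\qquad\tau\,\theta(u)z^\lambda u\,\tau.$$
Here $\tau\in T(\mathcal O)$, and the $u$'s represent a point of $\Sigma$. The invariant measures on the open cells are $|2\rho(t)|\,du_1dt\,du_2$ and $|\rho(t)|\,dt\,du$. The volume of $Kz^\xi K$ has order $q^{-2\langle\rho,\xi\rangle}$. Counting points over finite fields therefore gives
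$$\operatorname{codim}\Omega_\Sigma=2n-\dim\Sigma,\qquad\text{respectively}\qquad n-\dim\Sigma.\tag{3.1}$$

A *move of type $i$* is the action of the $i$-th subgroup $\mathrm{SL}_2(\mathcal O)$. It acts on $Kz^\xi K$ on the left or on the right, and on $X(\mathcal O)$ by $x\mapsto x\cdot g$. These subgroups generate $K$. So if $\Omega\ne\mathbf O$, some move sweeps out a strictly larger irreducible set, with closure $\Omega'$. Among the $A_j$ only $A_i$ changes, so
$$\operatorname{val}\Omega'=\operatorname{val}\Omega-l\alpha_i^\vee\quad\text{with }l\ge0.$$

Let $a\ge1$ be the codimension of $\Omega$ in $\Omega'$. Restrict to the open subset of $\Omega'$ where the valuations that the move preserves take their generic values. This subset meets $\Omega$. Pulling $\Omega$ back along the action map shows that $a$ is at least the codimension in $\mathrm{SL}_2(\mathcal O)$ of the following condition: the valuation of $A_i$ at the moved point exceeds its minimum by at least $l$.

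(1) A right move replaces $A_i$ by $xA_i+yB_i$ with $(x,y)$ primitive, so the condition has codimension $l$. Left moves are similar. Hence $a\ge\max(1,l)$. By induction on the codimension, $\operatorname{val}\Omega=\xi+\lambda$ implies $\operatorname{codim}\Omega\ge n$.

If equality holds, every move that enlarges $\Omega$ has $l\ge1$. For a right move this means $\operatorname{val}B_i<\operatorname{val}A_i$ generically, and for a left move $\operatorname{val}C_i<\operatorname{val}A_i$. With (2.2) and (3.1), this proves (1).

When $\xi=0$, the right moves alone act transitively. This gives a sharper statement:

$(*)$ If $\Omega\subsetneq K$ has valuation $\lambda$ and codimension $n$, then generically $\operatorname{val}B_i<\operatorname{val}A_i$ for some $i$. The same holds with $C_i$ in place of $B_i$.

(2) Put $\Omega=\Omega_\Sigma$. By (1), it is an irreducible component of the locus where $\operatorname{val}A_j\ge n_j$ for all $j$. By $(*)$, neither $m_1$ nor $m_2$ vanishes identically on $\Sigma$. Suppose that $\dim m(\Sigma)\le1$.

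The connected group $T_{\rm ad}(\mathcal O)$ acts on $Y^0_\lambda$ by conjugation, so it preserves $\Sigma$. It scales $\chi_j(u_1)$ and $\chi_j(u_2)$ by mutually inverse units. The orbit of a point of $V\times V$ thus has dimension equal to the sum over $j$ of the larger of the two pole orders.

Hence there is an $i$ such that, at a general point of $\Sigma$:

- $\chi_j(u_1)$ and $\chi_j(u_2)$ are integral for $j\ne i$;
- $\chi_i(u_1)$ and $\chi_i(u_2)$ have simple poles;
- the product of their residues is constant.

By (2.2), this product is, up to sign, the leading coefficient of $B_iC_i/\det M_i$. Generically on $\Omega$ we have $\operatorname{val}A_i=n_i$ and $\operatorname{val}B_i=\operatorname{val}C_i=n_i-1$.

Multiply on the right by $x_{-i}(sz)$ with $s\in k$. This replaces $A_i$ by $A_i+szB_i$ and $C_i$ by $C_i+szD_i$. It fixes $B_i$, $\det M_i$ and the other $A_j$. So it keeps $\Omega$ inside the locus above, and therefore preserves $\Omega$. The constancy of the product now forces $\operatorname{val}D_i\ge n_i-1$.

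Apply the left move of type $i$. The resulting $\Omega'$ has valuation $\lambda-\alpha_i^\vee$ and codimension at most $n-1$, hence exactly $n-1$. On it, generically, $\operatorname{val}B_j\ge\operatorname{val}A_j$ for all $j$. For $j=i$ this is the bound on $D_i$. For $j\ne i$ it holds because the first row of $M_j$ is unchanged. By $(*)$ we get $\Omega'=K$, so $n=1$, a contradiction.

(3) On $X$ we have $C_i=-B_i$. The move acts by substitution on the binary form
$$A_ix^2+2B_ixy-D_iy^2,$$
whose discriminant is $B_i^2+A_iD_i=\det M_i$. Let $e$ be the least valuation of its coefficients, and put $\delta=\operatorname{val}\det M_i-2e$. Up to a unit, the form is equivalent to $z^e(x^2-z^\delta y^2)$.

On primitive vectors, the condition $\operatorname{val}(x^2-z^\delta y^2)\ge l$ has codimension $\lceil l/2\rceil$ if $l\le\delta$. If $l>\delta$, it is empty or has codimension $l-\delta/2$. Therefore $a\ge\max(1,l/2)$, and $a=l/2$ only if $l$ is even and $2\le l\le\delta$.

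If $\Omega'=X(\mathcal O)$, then $\delta=0$. In that case $a\ge\max(1,l)\ge(l+1)/2$, and $a=(l+1)/2$ only for $l=1$. By induction, every $\Omega\ne X(\mathcal O)$ of valuation $\lambda$ has codimension at least $(n+1)/2$. With (3.1), this is the asserted bound.

Suppose equality holds for $\Omega=\Omega_\Sigma$, and $n\ge2$. Then a move that enlarges $\Omega$ has $l=2l'$ with $2\le l\le\delta$. Generically $\operatorname{val}A_i=e+2l'$. The discriminant then gives $\operatorname{val}B_i\ge e+l'$, and so $\operatorname{val}D_i=e$.

The action of $x_{-i}(sz^{l'})$ keeps $\operatorname{val}A_i\ge e+2l'$, so it preserves $\Omega$, as in (2). It replaces $B_i$ by $B_i-sz^{l'}D_i$ and fixes $\det M_i$. Now
$$\chi_i(u)^2=z^{-\langle\alpha_i,\lambda\rangle}B_i^2/\det M_i .$$
So $\chi_i(u)$ generically has a pole of order $l'\ge1$, with nonconstant leading coefficient. ∎

## 4. Kloosterman sheaves

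We work over $\mathbb F_q$ with $p\nmid2h^\vee$, using $\overline{\mathbb Q}_\ell\cong\mathbb C$. Fix a nontrivial character $\psi_0$ of $\mathbb F_q$, with Artin–Schreier sheaf $\mathcal L_{\psi_0}$. At a place $v$ of $\mathbb F_q(z)$, put $\psi_v(x)=\psi_0(\operatorname{tr}\operatorname{res}_v x\,dz)$.

### 4.1. Spherical sheaves

Let $\mathcal L$ be the ample generator of the Picard group of the stack of $G$-bundles on $\mathbb P^1$. We use the following standard facts [Fal, Gar, BD].

- At a rational point $v$, the bundle $\mathcal L$ defines a central extension $\widehat G_v$ of the loop group by $\mathbb G_m$.
- This extension splits over the arc group and over the loop groups of $U$ and $\theta(U)$.
- The quotient of $\widehat G_v(\mathbb F_q)$ by the squares in $\mathbb F_q^\times$ is the double cover.
- The extensions at $0$ and $\infty$ are inverse to each other over $G[z,z^{-1}]$.

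Let $\mathcal S_\kappa$ be the intersection complex of the closure of $Kz^\kappa K$, placed in degree $0$ on the open stratum. Its trace function is $q^{-\langle\rho,\kappa\rangle}h_\kappa$.

Let $\widetilde{\mathcal S}_\kappa$ be the analogous complex on $\widehat G_0$. It extends the bi-$K$-equivariant quadratic Kummer sheaf on the preimage of $Kz^{2\kappa}K$, normalized to have trace $1$ at $\mathbf s(z^{2\kappa})$. Both complexes are pure, and self-dual up to shift and twist.

**Lemma 4.1.** *The trace function of $\widetilde{\mathcal S}_\kappa$ is $q^{-2\langle\rho,\kappa\rangle}\tilde h_\kappa$.*

*Proof.* Finkelberg and Lysenko [FL] show that, over $\overline{\mathbb F}_q$, these sheaves are the simple objects of a tensor category of representations. The group has roots $2\alpha^\vee$, and $\widetilde{\mathcal S}_\kappa$ has extreme weight $2\kappa$. Cohomology along the semi-infinite orbits is concentrated in one degree and gives the weight spaces. This citation is our only use of the hypothesis $p\nmid h^\vee$.

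Frobenius acts as a tensor autoequivalence that respects the weight functors and fixes the simple objects. So it acts through conjugation by an element $s$ of the dual torus. The Satake transform of the normalized trace function is therefore
$$\sum_\mu\dim V_\kappa(\mu)\,(\mu-\kappa)(s)\,e^{2\mu},$$
where $V_\kappa$ is the representation of the dual group of $G$ with extreme weight $\kappa$.

This sum is Weyl invariant. Hence $\alpha_i^\vee(s)^{\langle\alpha_i,\kappa\rangle}=1$ for all $i$ and $\kappa$. For our types the integers $\langle\alpha_i,\kappa\rangle$ generate $\mathbb Z$, so $s=1$. ∎

### 4.2. The family

Fix $\kappa$ antidominant, $\lambda\ge0$, $\epsilon\in T(\mathbb F_q)$ and $N>n$. Put $\mu=2\kappa+\lambda$. Let $\mathcal B$ be the smooth variety of pairs $(Q,c)$ such that:

- $Q_i$ is a monic polynomial of degree $n_i$;
- $c_i$ is a polynomial of degree less than $N$, prime to $z\prod_j Q_j$.

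We also write $Q$ for $\prod_j Q_j$, and put
$$t_Q=\epsilon z^{2\kappa}\prod_i\alpha_i^\vee(Q_i).$$
We treat two cases together.

| case | $\mathbf G$ | $\mathbf X$ | $\boldsymbol\chi_c$ | $\mathcal S$ | $d$ |
|---|---|---|---|---|---|
| (X) | $G$ | $X$ | $2\chi_c(u)$ | $\mathcal S_\kappa$ | $0$ |
| (G) | $G\times G$ | $G$ | $\chi_c(u_1)+\chi_c(u_2)$ | $\widetilde{\mathcal S}_\kappa$ on the second factor | $n$ |

In case (G) the action is $x\cdot(g_1,g_2)=\theta(g_1)xg_2$. Let $\mathbf T$ and $\mathbf U$ be the torus and unipotent subgroup of $\mathbf G$. The open cell of $\mathbf X$ is $T\times\mathbf U$.

Let $\overline{\mathbf G/\mathbf U}$ be the affine closure of $\mathbf G/\mathbf U$. The functions $A_i$ extend to $\mathbf G$-invariant functions on $\mathbf X\times\overline{\mathbf G/\mathbf U}$. Let $\overline{\mathcal Z}$ classify the following data:

- a point $(Q,c)$ of $\mathcal B$;
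- $\mathbf G$-bundles $\mathcal E,\mathcal E'$ on $\mathbb A^1$, identified away from $0$, with relative position in the support of $\mathcal S$;
- a section $\varkappa$ of $(\overline{\mathbf G/\mathbf U})_{\mathcal E}$ and a section $x$ of $\mathbf X_{\mathcal E'}$, with $A_i(x,\varkappa)=(t_Q)_i$ for all $i$.

Away from the zeros of $zQ$, the pair $(x,\varkappa)$ trivializes the bundles so that $x=t_Q$. Thus $\overline{\mathcal Z}$ is closed in a Beilinson–Drinfeld convolution Grassmannian. The orders of vanishing of $\varkappa$ are bounded by $\lambda$, and the remaining poles are bounded as in §2.1. Hence $\overline{\mathcal Z}\to\mathcal B$ is proper.

Let $j:\mathcal Z\hookrightarrow\overline{\mathcal Z}$ be the open part where $\varkappa$ is a $\mathbf U$-reduction, and let $\mathrm{pr}:\mathcal Z\to\mathcal B$ be the projection. Trivialize that reduction over $\mathbb A^1$. Then $x=t_Q\cdot u$, where $u$ has poles only at the zeros of $zQ$. Put
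$$\Phi=-\operatorname{res}_\infty\boldsymbol\chi_c(u)\,dz,\qquad\mathcal F=\mathcal S\otimes\Phi^*\mathcal L_{\psi_0},\qquad\mathcal K=R\,\mathrm{pr}_!\mathcal F .$$

In case (G), $\mathcal S$ is pulled back as follows. The element $x=\theta(u_1)t_Qu_2$ lies in $G[z,z^{-1}]$. At $\infty$ we have $t_Q\in\epsilon z^\mu T_1$, where $T_1=T(1+z^{-1}k[[z^{-1}]])$. The lifts of $\epsilon z^\mu$ by $\mathbf s$, of $T_1$, and of the unipotent factors give a lift of $x$ to $\widehat G_\infty$. This determines a lift to $\widehat G_0$, at which we evaluate $\widetilde{\mathcal S}_\kappa$.

**Proposition 4.2.** *At $(Q,c)\in\mathcal B(\mathbb F_q)$, the traces of Frobenius on $\mathcal K$ in cases (X) and (G) are*
$$q^{-\langle\rho,\kappa\rangle}\prod_{v\mid zQ}I_c(t_Q,\phi_v),\qquad q^{-2\langle\rho,\kappa\rangle}\prod_{v\mid zQ}J_c(\mathbf s(t_Q),f_v).$$
*Here $\phi_v=\phi_0*h_\kappa$ and $f_v=\tilde h_\kappa$ at $v=0$, and they are the basic functions $\phi_0$, $f_0$ at the other places. The same holds over every finite extension of $\mathbb F_q$.*

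*Proof.* A point of the fibre is the collection of polar parts of $u$ at the places $v\mid zQ$, together with $\mathcal E'$. Also $\Phi$ is the sum of the local residues. In case (X), the Grothendieck trace formula gives the result.

In case (G), Hilbert reciprocity shows that the rational splitting sends $x$ to the element whose component at every place is $\theta(u_1)\mathbf s(t_Q)u_2$. On $G(\mathbb F_q[z,z^{-1}])$ it agrees with the geometric splitting, because root subgroups generate this group. So the value of $\tilde h_\kappa$ at our lift to $\widehat G_0$ is
$$\prod_{v\ne\infty}f_v(\theta(u_1)\mathbf s(t_Q)u_2).$$
Now apply Lemma 4.1 and the trace formula. ∎

### 4.3. Purity

**Proposition 4.3.** *The complex $\mathcal K$ is pure. Up to Tate twist, the Verdier dual of $\mathcal K[\dim\mathcal B+d]$ is the same complex formed with $\psi_0^{-1}$.*

*Proof.* For $M\in\mathbb Z$, let $\mathbf U_M$ be the conjugate of $\mathbf U(k[[z^{-1}]])$ by $z^{2M\rho^\vee}$. These groups increase with $M$. Take $M$ large; in particular $2M>N$.

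Let $\mathcal N$ classify pairs $(\mathcal E,\varkappa)$ on $\mathbb A^1$, with $\varkappa$ generically a $\mathbf U$-reduction, together with a trivialization of that reduction on the punctured disc at $\infty$ up to $\mathbf U_{-M}$. This is an open substack of Drinfeld's compactification, for a suitable $\mathbf T$-bundle on $\mathbb P^1$. Let $\mathcal N^\circ$ be the locus where $\varkappa$ is a reduction everywhere.

The residue of $\boldsymbol\chi_c\,dz$ vanishes on $\mathbf U_{-M}$. So comparing the trivialization at $\infty$ with one over $\mathbb A^1$ defines a function on $\mathcal N^\circ\times\{c\}$. Let $\mathcal W$ be its Artin–Schreier sheaf. In case (G), regard $\mathcal W$ as a sheaf on the gerbe of square roots of $\mathcal L(\mathcal E_1)^{-1}\otimes\mathcal L(\mathcal E_2)$, using the canonical trivialization over $\mathcal N^\circ$.

*Step 1: the $*$-extension of $\mathcal W$ vanishes at each boundary point where the $c_i$ do not vanish at the zeros of $\varkappa$.*

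After adding level structure at $\infty$, any given $\mathbf U_{M'}$ acts by regluing, through a finite-dimensional quotient. The action lifts to $\mathcal L$. The sheaf $\mathcal W$, and hence its $*$-extension, is equivariant against the residue of $\boldsymbol\chi_c\,dz$.

At a boundary point, saturate $\varkappa$ to a Borel reduction and trivialize it over $\mathbb A^1$. Then $\varkappa$ is given by some $\tau\in\mathbf T(k(z))$. At some point $v$, the valuation of $\tau$ is a nonzero sum of simple coroots. So there is a simple root $\alpha$ such that $\alpha(\tau)$ vanishes at $v$.

For a polynomial $f$, the element $x_\alpha(f)$ is an automorphism of $(\mathcal E,\varkappa)$. In the frame of $\varkappa$ it becomes $x_\alpha(f/\alpha(\tau))$. Since $c_\alpha(v)\ne0$, we can choose $f$ so that $c_\alpha f\,dz/\alpha(\tau)$ has nonzero residue at $\infty$. The multiples of $f$ then give a copy of $\mathbb G_a$ in the stabilizer on which the character is nontrivial. Hence the stalk vanishes.

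*Step 2: a smooth map.*

Let $\mathcal N'\to\mathcal N$ classify in addition the modification $\mathcal E'$. Smooth-locally it is the product of $\mathcal N$ and a Schubert variety. A point of $\overline{\mathcal Z}$ has a trivialization at $\infty$, which we may change by $\mathbf U_M$. This gives a map
$$\varrho:\overline{\mathcal Z}\times(\mathbf U_M/\mathbf U_{-M})\to\mathcal N'\times\{c\}.$$
We claim that $\varrho$ is smooth.

Apart from the open condition that $c$ is prime to $zQ$, its fibre is the space of sections $x$ of $\mathbf X_{\mathcal E'}$ over $\mathbb A^1$ whose germ at $\infty$ lies in $(\epsilon z^\mu T_1)\cdot\mathbf U_M$. Indeed, for such an $x$, the bound on the modification shows that the $A_i(x,\varkappa)$ are the coordinates of a unique $t_Q$.

The obstructions to deforming $x$ lie in $H^1(\mathbb P^1,\mathcal T)$. Here $\mathcal T$ is the vector bundle that equals $x^*T\mathbf X$ over $\mathbb A^1$, and has the lattice
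$$z^{-1}\mathfrak t[[z^{-1}]]\oplus\operatorname{Lie}\mathbf U_M$$
at $\infty$. Let $\mathcal T'$ be the subbundle that is generically tangent to the $\mathbf U$-orbits. For large $M$ we have $H^1(\mathcal T')=0$.

The quotient $\mathcal T/\mathcal T'$ is a lattice in $\mathfrak t(k(z))$. Extend the generic Borel reduction to $\mathcal E'$ and trivialize it over $\mathbb A^1$. The action of $\operatorname{Lie}\mathbf T[z]$ then gives regular vector fields. Their images fill out $\mathfrak t[z]$, because $p\neq2$. So $\mathcal T/\mathcal T'$ contains $\mathfrak t\otimes\mathcal O(-1)$ with torsion quotient, and its $H^1$ vanishes.

Thus $H^1(\mathcal T)=0$. By semicontinuity, one $M$ works at all points. This proves the claim.

Since $\mathbf X$ has an invariant volume form, $\deg\mathcal T$ depends only on $\mu$ and $M$. So $\varrho$ has constant relative dimension, and $\mathcal Z$ is equidimensional. Where $zQ$ has simple zeros, the fibres of $\mathrm{pr}$ are nonempty of dimension $d$. Hence $\dim\mathcal Z=\dim\mathcal B+d$.

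*Step 3: conclusion.*

In case (G), the twisted product $\mathcal W\,\tilde\boxtimes\,\mathcal S$ lives on the gerbe of square roots of $\mathcal L(\mathcal E_1)^{-1}\otimes\mathcal L(\mathcal E_2')$. Over $\mathbb A^1$, the section $x$ identifies $\mathcal E_2'$ with the twist of $\mathcal E_1$ by $g\mapsto\theta(g)^{-1}$. The lift of $x$ at $\infty$ therefore trivializes this gerbe on the whole source of $\varrho$. It is the same lift as in §4.2.

In both cases, $\varrho^*(\mathcal W\,\tilde\boxtimes\,\mathcal S)$ is $\mathcal F$ tensored with an Artin–Schreier sheaf that is lisse on the whole source. By Step 1 and smooth base change, $j_!\mathcal F=Rj_*\mathcal F$. Also $\mathcal F[\dim\mathcal Z]$ is pure, and its dual is obtained by inverting $\psi_0$. Since $\overline{\mathcal Z}\to\mathcal B$ is proper, the proposition follows [BBD]. ∎

### 4.4. Supports

**Theorem 4.4.** *In both cases, $\mathcal K[\dim\mathcal B+d]$ is the intermediate extension of a pure lisse sheaf on a dense open subset of $\mathcal B$.*

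*Proof.* Fix a geometric point $Q$. Write $\lambda=\sum_v\lambda_v$ according to the zeros of the $Q_i$, and put $n_v=\langle\rho,\lambda_v\rangle$. Put $d_v=0$ in case (X) and $d_v=n_v$ in case (G).

By the Künneth formula, the stalk of $\mathcal K$ is a tensor product of local complexes $\mathcal K_v$. Each depends only on a jet of $c$ at $v$, and these jets vary independently.

In case (G), the sheaf on the fibre differs from the exterior product of the local sheaves by a rank one local system of order at most two. That system is itself an exterior product on each connected component, and the estimates below allow any such twist. Since units are now squares, we may normalize the local torus element to be a power of the uniformizer. This only multiplies $c$ by a fixed unit.

Say that $\mathcal K_v$ has *level at most $e$* if, for every $j$, the jets $c$ with $H^j(\mathcal K_v)\ne0$ form a set of codimension at least $j-e$. There are three kinds of points to consider.

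(a) *Either $v\ne0$ and $n_v=1$, or $v=0$ and $n_0=0$.* Then $\mathcal K_v$ is concentrated in degree $d_v$. Indeed, the local variety is finite, or it is $\mathbb G_m$ and the phase has a simple pole at each end.

(b) *$v\ne0$ and $n_v\ge2$.* We claim that the level is at most $d_v+n_v-2$.

Let $L$ be the twisting local system, and put $P=Rm_!L$. Let $V_e$ be the locus where the fibres of $m$ have dimension $e$. Proposition 3.1(2) and (3) give
$$2e+\dim V_e\le d_v+n_v-2\quad\text{for all }e\text{ with }V_e\ne\emptyset.$$
So $P$ lies in perverse degrees at most $d_v+n_v-2$. The Fourier–Deligne transform is exact for the perverse t-structure [KL]. In case (X) this is the claim.

In case (G) we obtain the bound for the phase $\chi_c(u_1)+\chi_{c'}(u_2)$, as a function of $(c,c')$. The connected group $T_{\rm ad}(\mathcal O)$ preserves the isomorphism class of $L$. So for units $c,c'$, the cohomology depends only on the products $c_ic_i'$. Squaring is étale on units, and the bound therefore also holds on the diagonal $c=c'$.

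(c) *$v=0$ and $n_0\ge1$.* We claim that $H^j(\mathcal K_0)=0$ for $j\ge d_0+n_0$. So the level is at most $d_0+n_0-1$.

In case (X), first integrate over $u$ with $\mathcal E'$ fixed. The geometric Casselman–Shalika formula [FGV, Theorem 1] says that the result vanishes off the $U(F)$-orbit of $z^{-\kappa}$. On that orbit it is the Artin–Schreier sheaf of $\boldsymbol\chi_c$, in degree $0$. So $\mathcal K_0$ is the compactly supported cohomology of a rank one sheaf on $Y^X_{\lambda_0}$. Proposition 3.1(3) gives the claim.

In case (G), stratify by the double cosets $Kz^\xi K$ with $\xi$ antidominant. Put $s=\langle\rho,\xi-2\kappa\rangle$. The corresponding stratum has dimension at most $n_0-s$, by Proposition 3.1(1). If $s>0$, the stalks of $\widetilde{\mathcal S}_\kappa$ there lie in degrees less than $2s$. So these strata contribute only in degrees less than $2n_0$.

On the open stratum, let $\Sigma$ be a component of dimension $n_0$. By Proposition 3.1(1), we may suppose that $m_2\ne0$ on $\Sigma$. The span of $m_2(\Sigma)$ is stable under $T_{\rm ad}(\mathcal O)$, so it contains one of the lines $z^{-1}\mathcal O/\mathcal O$. Hence $\operatorname{res}\chi_c(u_2)\,dz$ is not identically zero on $\Sigma$.

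Along a general orbit of $\rho^\vee(y)$, $y\in\mathbb G_m$, the phase is $ay+b/y$ with $a\ne0$. The local system is thus wildly ramified there, and so it is nontrivial. Therefore $\Sigma$ contributes nothing in degree $2n_0$. This proves (c).

Now stratify the space of $Q$ by the multiplicities of the zeros. The stratum of our point has codimension
$$\nu=n_0+\sum_{v\ne0}(n_v-1),$$
where the sum runs over the zeros of $Q$. If $\nu=0$, then $\mathcal K$ is concentrated in degree $d$, by (a). If $\nu>0$, then (a), (b) and (c) show that the levels add up to at most $d+\nu-1$. So over such strata, $\mathcal H^j(\mathcal K)$ is supported in codimension at least $j-d+1$ in $\mathcal B$.

This is the strict support condition for an intermediate extension. By Proposition 4.3, it also holds for the dual complex. ∎

## 5. Proof of Theorem 1.1

### 5.1. Positive characteristic

Write $\mathcal K^X$ and $\mathcal K^G$ for the two complexes. Let
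$$R=\prod_i\ \prod_{Q_i(w)=0}c_i(w).$$
This is an invertible regular function on $\mathcal B$.

The factors $\Delta_v$ satisfy the product formula. They equal $1$ on units at the finite places, and $t_Q/\epsilon z^\mu$ is a square unit at $\infty$. Hence, for every $Q$,
$$\prod_{v\mid zQ}\Delta_v(t_Q)=\Delta_\infty(t_Q)^{-1}=\Delta_0(\epsilon z^\mu)=q^{\langle\rho,\kappa\rangle}\Delta_0(\epsilon z^\lambda).$$
Suppose that $zQ$ has simple zeros. Then Lemma 2.1 and Proposition 4.2 give
$$\operatorname{tr}\mathcal K^G=\Delta_0(\epsilon z^\lambda)\,\eta(R)\,\operatorname{tr}\mathcal K^X\quad\text{at }(Q,c).\tag{5.1}$$

The same holds over $\mathbb F_{q^m}$ for every $m$. By the Hasse–Davenport relation, the first factor on the right is then $(-1)^n\beta^m$, for a constant $\beta$.

Twist $\mathcal K^X$ by the Kummer sheaf of $R$ and by the constant Weil sheaf attached to $\beta$. By Chebotarev's theorem, its generic lisse sheaf has the same semisimplification as that of $\mathcal K^G[n]$. Both lisse sheaves are pure, and so they are geometrically semisimple [BBD]. Intermediate extension is exact on such sheaves, because exactness can be checked over $\overline{\mathbb F}_q$, where the sequences split. By Theorem 4.4, the identity (5.1) therefore holds at every point of $\mathcal B(\mathbb F_q)$.

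Take $Q_i=z^{n_i}$ and $c_i(0)=1$. Then $R=1$, and (5.1) becomes
$$J_c(\mathbf s(\epsilon z^\mu),\tilde h_\kappa)=\Delta(\epsilon z^\mu)\,I_c(\epsilon z^\mu,\phi_0*h_\kappa)\tag{5.2}$$
over $F=\mathbb F_q((z))$. Both sides depend only on the $c_i$ modulo $z^{n_i}$. So (5.2) holds for all $c_i\in1+z\mathcal O$. If $\mu-2\kappa\not\ge0$, both sides vanish.

Every $t\in T(F)$ has the form $\tau^2\epsilon z^\mu$ with $\tau\in T(1+z\mathcal O)$. Conjugating the variables of integration by $\tau$ turns the identity at $t$ into (5.2), with $c_i=\alpha_i(\tau)^{-1}$.

Finally, every $\psi$ of conductor $\mathcal O$ has the form $x\mapsto\psi_0(\operatorname{res}\,ax\,dz)$, for some $\psi_0$ and some $a\in1+z\mathcal O$. The factor $a$ can be absorbed in $c$. It does not change $\Delta$, because it is a square. The $h_\kappa$ span $\mathcal H$, so the theorem holds in characteristic $p\nmid2h^\vee$.

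### 5.2. Characteristic zero

Macdonald's formula holds for $\widetilde G$ with every coroot replaced by its double. It follows by Casselman's argument from the Gindikin–Karpelevich formula for covers (see [McN, GG]). Let $h$ be the characteristic function of $K\varpi^\kappa K$. The formula shows that $\tilde h$ is $q^{\langle\rho,\kappa\rangle}$ times the genuine bi-$K$-invariant function that is supported over $K\varpi^{2\kappa}K$ and equals $1$ at $\mathbf s(\varpi^{2\kappa})$.

To evaluate that function at $\theta(u_1)\mathbf s(t)u_2$, write the underlying element as $g\varpi^{2\kappa}g'$. Here $g$ and $g'$ are products of a bounded number of integral root elements. A bounded number of Steinberg relations brings this product to Gauss form. The value is therefore a product of boundedly many Hilbert symbols of definable quantities. So it is definable in the Denef–Pas language, uniformly in $\kappa$.

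The factor $\Delta$ is a product of Gauss sums and integral powers of $q$. Hence the difference of the two sides of Theorem 1.1 is a motivic exponential function of $(t,\kappa)$.

By the transfer principle [CL, CGH], for large $p$ the identical vanishing of such a function, for all $\psi$, depends only on the residue field. The theorem now follows from §5.1. ∎

## 6. Proof of Theorem 1.2

Let $S$ be a finite nonempty set of places outside which $\psi$ and $\tilde\pi$ are unramified. Let $\mathcal H^S$ be the spherical Hecke algebra of $G$ away from $S$. Through $h\mapsto\tilde h$, it acts on $\tilde\pi$ by a character $\mathbf e$. Write $[U]=U(\mathbb F)\backslash U(\mathbb A)$.

### 6.1. The two trace formulas

For a genuine test function $f$ on $\widetilde G(\mathbb F_S)$ and $h\in\mathcal H^S$, put
$$\mathbb J(f,h)=\int_{[U]^2}\sum_{\gamma\in G(\mathbb F)}(f\otimes\tilde h)(u_1^{-1}\gamma u_2)\,\psi(\chi(u_2)-\chi(u_1))\,du_1du_2 .$$
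For a test function $\phi$ on $X(\mathbb F_S)$, let
$$\Theta_{\phi,h}(g)=\sum_{x\in X(\mathbb F)}\big(\phi\otimes(\phi_0^S*h)\big)(x\cdot g),\qquad\mathbb I(\phi,h)=\int_{[U]}\Theta_{\phi,h}(u)\,\psi(2\chi(u))\,du .$$

Call $f$ *regular* if it is supported over the open cell $Un_0TU$ at every place of $S$. In that case $t\mapsto J(\mathbf s(t),f(n_0\,\cdot))$ is a test function on $T(\mathbb F_S)$. Since the open cell of $X$ is $T\times U$, we can choose $\phi$ supported on it with
$$J(\mathbf s(t),f(n_0\,\cdot))=\Delta_S(t)\,I(t,\phi)\quad\text{for all }t\in T(\mathbb F_S).$$

Only the open cells contribute to $\mathbb J$ and $\mathbb I$. By (2.1), the two expressions unfold to sums over $t\in T(\mathbb F)$ of products of the local integrals $J$ and $I$. Theorem 1.1 and the product formula for $\Delta$ give
$$\mathbb J(f,h)=\mathbb I(\phi,h)\quad\text{for all }h\in\mathcal H^S.\tag{6.1}$$

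At a fixed level, the Whittaker functional is the inner product with a compactly supported function. By the spectral theorem,
$$\mathbb J(f,h)=\int\hat h\,d\mu_f,$$
where $\mu_f$ is a complex measure on a compact set of $*$-characters of $\mathcal H^S$.

**Lemma 6.1.** *There is a regular $f$ with $\mu_f(\{\mathbf e\})\ne0$.*

*Proof.* The $\mathbf e$-eigenspace in $L^2$ is an admissible unitary representation of $\widetilde G(\mathbb F_S)$ [MW]. Let $\sigma=\tilde\pi_S$. The global Whittaker functional restricts to functionals $\ell_1,\dots,\ell_k$ on the orthogonal copies of $\sigma$ in this space, and we may suppose $\ell_1\ne0$. Choose $y'$ with $\ell_1(y')\ne0$, and put
$$\ell=\sum_j\overline{\ell_j(y')}\,\ell_j .$$
Since $\ell(y')>0$, this is a nonzero Whittaker functional on $\sigma$.

Call $a\in T(\mathbb F_S)$ *deep* if it is a square and all the $|\alpha_i(a)|_v$ with $v\in S$ are sufficiently small. We lift such $a$ by $\mathbf s$.

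By hypothesis, $\sigma$ is a quotient of a principal series. The smaller Bruhat cells carry no Whittaker functional. So the pullback of $\ell$ is nonzero on the functions supported in the open cell, and there it has the form
$$y\mapsto\int_{U(\mathbb F_S)}\langle y(n_0u),y^*\rangle\,\psi(-\chi(u))\,du,\qquad y^*\ne0.$$
Choose such a $y$ for which the same integral without $\psi$ is nonzero. Then $\ell(\sigma(a)y)\ne0$ for all deep $a$, because $\psi(\chi(aua^{-1}))=1$ on the support of $y$.

By admissibility, there is an $f_1$ that acts on $\sigma$ by $\varphi\mapsto\langle\varphi,y'\rangle y$ and kills all other summands of the eigenspace. Let $f_a(g)=f_1(a^{-1}g)$. Then, up to a positive constant,
$$\mu_{f_a}(\{\mathbf e\})=\ell(\sigma(a)y)\ne0 .$$

It remains to replace $f_a$ by a regular function. The idea is close to [BH]. At a place of $S$, no nonzero distribution on the complement of the open cell is left $U$-invariant and right $(U,\psi)$-equivariant. This follows from the stabilizer criterion of [BZ].

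So any local test function is the sum of a function supported on the open cell and finitely many terms of the form
$$L(u)R(u')f'-\psi(\chi(u'))^{-1}f'.$$
Here $L$ and $R$ denote left and right translation. Translating on the left by a deep $a$ replaces each $u$ by $aua^{-1}$, on which $\psi\circ\chi$ is trivial. The translated terms are therefore killed by $\mathbb J(\cdot,h)$ for every $h$.

Doing this at every place of $S$ gives a regular $f$ with $\mu_f=\mu_{f_a}$. ∎

### 6.2. End of the proof

Suppose first that $\mathbf e$ agrees almost everywhere with the character of a representation induced from a cuspidal representation of a proper Levi subgroup. Then a constituent of that representation is an automorphic Shimura lift. Assume from now on that this is not the case.

Take $f$ as in Lemma 6.1 and $\phi$ as in (6.1). There is a compactly supported function $P$ on $G(\mathbb F)\backslash G(\mathbb A)$, unramified outside $S$, such that
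$$\mathbb I(\phi,h)=\int\Theta_{\phi,1}\cdot R(h)P .$$
Write $P=P_0+P_1$, with $P_0$ cuspidal and $P_1$ a sum of pseudo-Eisenstein series [MW].

Only finitely many families of cuspidal data occur in $P_1$. Each family is a torus, and it maps finitely to the spectrum of the Hecke algebra at any one unramified place. So the Hecke characters of these families form a Zariski closed set, which does not contain $\mathbf e$. Choose $h_1\in\mathcal H^S$ that vanishes on this set and has $\mathbf e(h_1)=1$. Then $R(h_1)P_1=0$, and (6.1) gives
$$\int\widehat{hh_1}\,d\mu_f=\int\Theta_{\phi,1}\cdot R(hh_1)P_0\quad\text{for all }h\in\mathcal H^S.$$

The right side is a finite sum over cuspidal Hecke characters. By the Stone–Weierstrass theorem, the two sides have the same atom at $\mathbf e$, and this atom is nonzero. So there is an irreducible cuspidal $\pi$ with Hecke character $\mathbf e$ such that the component $P_\pi$ of $P_0$ satisfies
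$$\int\Theta_{\phi,1}\,P_\pi\ne0 .$$

Thus $\pi$ is a Shimura lift of $\tilde\pi$. Since $P_\pi\ne0$, it has a nonzero Whittaker coefficient. Unfolding $\Theta_{\phi,1}$ over the $G(\mathbb F)$-orbits in $X(\mathbb F)$ shows that some translate of $P_\pi$ has a nonzero integral over $H_x(\mathbb F)\backslash H_x(\mathbb A)$, for some $x\in X(\mathbb F)$. ∎
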